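\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Fp}{\mathbb{F}_p}
\title{An incidence bound for curves in every dimension, and bilinear sums in fields of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $P$ be a set of points in $F^d$, where $F$ is a field of characteristic $p$, and let $L$ be a set of curves from a non-degenerate $d$-parameter algebraic family. We show that there are
$O\big((|P||L|)^{\frac{d}{2d-1}}+|P||L|/p^{d-1}+|P|+|L|\big)$
incidences. The case $d=2$ contains the Szemer\'edi--Trotter theorem. We deduce a power saving for bilinear exponential sums over arbitrary sets $A,B\subseteq\Fp$ of size $p^{1/4+\epsilon}$, for every polynomial phase of bounded degree and large enough rank. This proves Bourgain's conjecture on the extractors $xy+\dots+x^dy^d$ at every rate above $1/4$. The best rate previously known for these polynomials over prime fields was $1/3$.
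\end{abstract}

\section*{Notation}
\subsection*{Asymptotic notation}
The statements $X\ll Y$, $Y\gg X$ and $X=O(Y)$ all mean that $|X|\le CY$ for a constant $C$. Over $\Fp$, the statement $X\lesssim Y$ means that $X\ll Y(\log p)^C$. Constants may depend on the parameters $d,\Delta,s,\epsilon$ below, but never on the field, the sets, or the coefficients of the polynomials involved. We put $e_p(x)=e^{2\pi i x/p}$.

\subsection*{Algebraic notation}
Throughout, $d\ge2$ and $F$ is a field of characteristic $p$. In characteristic zero we set $p=\infty$ and $1/p=0$. Varieties are taken over the algebraic closure. A \textit{vector field} is a derivation of a polynomial ring, and its degree is the largest degree of its coefficients. We write $[X,Y]=XY-YX$.

B\'ezout's theorem \cite{fulton} is used in two forms. First, a polynomial of degree $a$ that is not identically zero on an irreducible curve $C$ has at most $a\deg C$ zeros on $C$, where zeros at smooth points are counted with multiplicity. Second, the degrees of the irreducible components of the common zero set of $j$ polynomials of degree at most $\Delta$ add up to at most $\Delta^j$.

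\section{Introduction}
\subsection{Incidences}
Szemer\'edi and Trotter \cite{ST} proved that $N$ points and $N$ lines in $\mathbb{R}^2$ have $O(N^{4/3})$ incidences. In $\Fp^2$, Bourgain, Katz and Tao \cite{BKT} were the first to beat the trivial exponent $3/2$. For $N<p$ their saving was made explicit by Helfgott and Rudnev \cite{HR}, and raised to $1/806-o(1)$ by Jones \cite{jones} and to $1/30$ by Stevens and de Zeeuw \cite{SdZ}. The problem has now been settled by Lewko \cite{lewko1}, and independently by Miao and Xie \cite{MX}:

\begin{theorem}[Lewko, Miao--Xie]\label{theorem:lewko}
A finite set $P$ of points and a finite set $L$ of lines in $F^2$ have
$O\big((|P||L|)^{2/3}+|P||L|/p+|P|+|L|\big)$ incidences.
\end{theorem}

Le Quang-Ham \cite{le} has extended this to two-parameter families of plane curves.

Lines in the plane depend on two parameters, and those through a given point depend on one. The corresponding object in $F^d$ is a $d$-parameter family of curves. A basic example is the family of translates of the moment curve $(x,x^2,\dots,x^d)$, with $p>d$. For $N$ points and $N$ such curves, counting paths of length $d$ in the incidence graph gives the trivial bound $O(N^{1+1/d})$.

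Over $\mathbb{R}$ one can do better by polynomial partitioning \cite{GK}. For curves with two degrees of freedom that do not concentrate on subvarieties, it gives $O(N^{1+1/(d+1)+\epsilon})$ \cite{SSS}. For certain three-parameter families in $\mathbb{R}^3$, Sharir, Solomon and Zlydenko \cite{SSZ} obtained $O(N^{6/5})$. We shall prove the bound $O(N^{1+1/(2d-1)})$ in every dimension and over every field, provided that $N\le p^{d-1/2}$.

\subsection{Relation to exponential sums}
Given $f\in\Fp[x,y]$, sets $A,B\subseteq\Fp$ and complex weights with $|\alpha(a)|,|\beta(b)|\le1$, put
$$\Sigma_f(A,B)=\sum_{a\in A}\sum_{b\in B}\alpha(a)\beta(b)\,e_p(f(a,b)).$$
Terms of $f$ that involve only one variable can be absorbed into the weights. So for $f=\sum c_{ij}x^iy^j$ we define the \textit{rank} of $f$ to be the rank of the matrix $(c_{ij})_{i,j\ge1}$. For example $xy+\dots+x^dy^d$ has rank $d$, and so does $h(x+y)$ when $\deg h=d+1<p$.

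Suppose that $\Sigma_{tf}(A,B)$ saves a fixed power of $p$ over $|A||B|$ for all $t\ne0$ and all sets with $|A|,|B|\ge p^\rho$. Then the values $f(a,b)$ are equidistributed in intervals of length comparable to $p$, with a power-saving error, and $f$ is said to give a \textit{two-source extractor at rate $\rho$}.

Classical methods reach rates above $1/2$. One of the main early applications of incidence bounds in $\Fp^2$ was Bourgain's theorem \cite{bourgain} that $xy+x^2y^2$ works at a rate slightly below $1/2$. He conjectured that polynomials of higher degree work at every positive rate; see also \cite{lewko2}. Using Theorem \ref{theorem:lewko}, Lewko \cite{lewko1} reached every rate above $1/3$.

Extractors at all positive rates have recently been obtained by Li \cite{li}, with a different construction, and by Lewko \cite{lewko2}, in extension fields of large degree. For Bourgain's question over prime fields, $1/3$ is the best rate that we know of in the literature.

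\subsection{Results}
Let $u=(u_1,\dots,u_d)$ and $v=(v_1,\dots,v_d)$, and let $g_1,\dots,g_{d-1}\in F[u,v]$ have degree at most $\Delta$. Write $Z$ for their common zero set. We regard $v$ as a point and $u$ as the label of a curve, and call them incident if $(u,v)\in Z$. Define two vector fields by
$$DR=\det(\nabla_vR,\nabla_vg_1,\dots,\nabla_vg_{d-1}),\qquad
ER=\det(\nabla_uR,\nabla_ug_1,\dots,\nabla_ug_{d-1}).$$
Both annihilate every $g_i$. Informally, $D$ slides the point along a fixed curve, and $E$ turns the curve about a fixed point.

The \textit{brackets} of length $1$ are $D$ and $E$. Those of length $j+1$ are $[D,X]$ and $[E,X]$, where $X$ has length $j$. An incidence $z\in Z$ is \textit{regular} if $D$ and $E$ are non-zero at $z$, and the values at $z$ of the brackets of length at most $d$ span a space of dimension $d+1$. That space is then the whole tangent space of $Z$ at $z$. Our main result is the following.

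\begin{theorem}\label{theorem:main}
Let $P,L\subseteq F^d$ be finite. The number of regular incidences $(u,v)\in L\times P$ is
\begin{equation}\label{eq:main}
\ll(|P||L|)^{\frac{d}{2d-1}}+\frac{|P||L|}{p^{d-1}}+|P|+|L|.
\end{equation}
\end{theorem}

When $d=2$ and $g_1=v_2-u_1v_1-u_2$, every incidence is regular, and we recover Theorem \ref{theorem:lewko}. Some hypothesis like regularity is needed in higher dimensions, since otherwise a planar configuration could be placed inside $F^d$. For translates of a single curve it is enough that the curve lies in no hyperplane.

\begin{theorem}\label{theorem:translates}
Let $\Gamma$ be an irreducible curve of degree at most $\Delta$ in $d$-space that lies in no hyperplane. For all finite $P,L\subseteq F^d$, the number of $(u,v)\in L\times P$ with $v-u\in\Gamma$ satisfies the bound \eqref{eq:main}.
\end{theorem}

Random subsets of $\Fp^d$ show that this is sharp for the moment curve when $|P||L|\ge p^{2d-1}$.

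Theorem \ref{theorem:translates} leads to a mean value estimate of Vinogradov's type for arbitrary sets. Let $\gamma=(\gamma_1,\dots,\gamma_d)$ consist of polynomials in $\Fp[x]$ of degree at most $\Delta$, with $1,\gamma_1,\dots,\gamma_d$ linearly independent. Write $J_s(A)$ for the number of solutions of
$$\gamma(a_1)+\dots+\gamma(a_s)=\gamma(a_{s+1})+\dots+\gamma(a_{2s}),\qquad a_i\in A.$$

\begin{theorem}\label{theorem:mean}
Let $s\ge d$ and $\theta_s=(d-1)(1-1/d)^{s-d}$. Every $A\subseteq\Fp$ satisfies
$$J_s(A)\lesssim|A|^{2s-(2d-1)+\theta_s}+\frac{|A|^{2s-1}}{p^{d-1}}.$$
\end{theorem}

For the moment curve, Newton's identities save a factor of $|A|^d$ over $|A|^{2s}$. Theorem \ref{theorem:mean} almost doubles that exponent for all $|A|\le\sqrt p$. Intervals show that the second term is necessary. From this we obtain our estimate for bilinear sums.

\begin{theorem}\label{theorem:bilinear}
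Let $f\in\Fp[x,y]$ have rank $d\ge2$ and degree at most $\Delta$. Let $\kappa=\frac1{4d-2}$ and $0<\epsilon<1$. If $|A|,|B|\ge p^\kappa$ and $|A||B|\ge p^{\frac12+\kappa+\epsilon}$, then
$$\Sigma_f(A,B)\ll p^{-\epsilon/(5s^2)}|A||B|,\qquad\text{where } s=d+\lceil d\log(4d/\epsilon)\rceil.$$
In particular $f$ gives a two-source extractor at every rate above $\frac{d}{4d-2}$.
\end{theorem}

These rates are $\frac13,\frac3{10},\frac27,\dots$, and they tend to $\frac14$. So Bourgain's conjecture holds at every rate above $1/4$. We do not prove it for smaller rates. Nor do we expect the first term of \eqref{eq:main} to be sharp for small sets when $d\ge3$.

We also record a consequence of sum-product type.

\begin{corollary}\label{theorem:doubling}
\textup{(i)} Let $\Gamma$ be as in Theorem \ref{theorem:translates}, and let $H\subseteq F^d$ be finite with $|H+H|\le\mu|H|$. Then
$$|H\cap\Gamma|\ll\mu\big(|H|^{\frac1{2d-1}}+|H|/p^{d-1}\big).$$
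\textup{(ii)} Let $A\subseteq F\setminus\{0\}$ be finite with $|A\cdot A|\le\mu|A|$, and let $b_1,\dots,b_d\in F$ be distinct. Then
$$|(A-b_1)\cap\dots\cap(A-b_d)|\ll\mu^d\big(|A|^{\frac{d}{2d-1}}+|A|^d/p^{d-1}\big).$$
\end{corollary}

For multiplicative subgroups, the exponent in (ii) is due to Shkredov and Vyugin \cite{SV}, who used Stepanov's method.

\subsection*{A sketch of the proof}
Suppose that every curve contains $k$ points and every point lies on $r$ curves, with $kr\le p$. We must show that there are $\gg r(kr)^{d-1}$ curves. If there are fewer, then some non-zero polynomial $R(u_1,v)$ vanishes on all of the curves and has degree much less than $r$ in $u_1$ and much less than $kr$ in $v$.

Consider the derivatives of $R$ transverse to one of the curves. They span a space of functions on the curve, of dimension at most $d$. At each of the $k$ points, the other curves through that point force one member of this space to vanish to order about $r$. A Wronskian would then have about $kr$ zeros, which is more than its degree allows. The only way out is that $ER$ vanishes on the whole curve.

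So $R$ still vanishes on all the curves after being differentiated by $D$ or $E$. By regularity, these two fields generate every direction. Taking $R$ to have least degree now gives a contradiction.

\subsection*{Acknowledgements}
The use of very unequal degrees, and the conversion of many concurrent curves into high-order contact, come from Lewko \cite{lewko1} and Miao and Xie \cite{MX}; see Yu \cite{yu} for a comparison. Their proofs end by intersecting two polynomials, a step suited to the plane. It is replaced here by Lemma \ref{theorem:key}. The descent from a polynomial of least degree is borrowed from work on the joints problem \cite{KSS}. Regularity is a form of H\"ormander's bracket condition, which plays a similar role for averages along curves in the work of Tao and Wright \cite{TW}. Theorems \ref{theorem:mean} and \ref{theorem:bilinear} are deduced by the scheme used for $d=2$ in \cite{bourgain,lewko1}.

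\section{Proof of Theorem \ref{theorem:main}}
We may assume that $F$ is algebraically closed. We may also assume that $p$ exceeds any given constant, as otherwise \eqref{eq:main} follows from the trivial bound $|P||L|$. Let $S$ be the set of regular incidences in $L\times P$, and suppose that it is non-empty.

We shall need a classical fact about Wronskians (compare \cite{stohr}). The appendix contains a proof.

\begin{lemma}\label{theorem:wronskian}
Let $C$ be an irreducible affine curve, $T$ a vector field tangent to $C$, and $z$ a smooth point of $C$ with $T(z)\ne0$. Let $f_1,\dots,f_e$ be polynomials of degree at most $a$ that are linearly independent on $C$, and suppose that $a\deg C<p$. Then
$$\Omega=\det\big(T^{i-1}f_j\big)_{1\le i,j\le e}$$
is not identically zero on $C$. If a non-trivial linear combination of the $f_j$ vanishes on $C$ to order at least $n$ at $z$, then $\Omega$ vanishes there to order at least $n-e+1$.
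\end{lemma}

\subsection{Null polynomials}
The aim of this subsection is to show that no polynomial of suitably small degree vanishes on all the curves of a rich configuration.

\subsubsection{Local co-ordinates}
Invertible linear changes of $u$ and of $v$ multiply $D$ and $E$ by non-zero constants. Since $S$ is finite and $F$ is infinite, we may therefore assume that $Dv_1$ and $Eu_1$ are non-zero at every point of $S$. Put
$$G=Dv_1,\qquad \xi=(\xi_1,\dots,\xi_d)=(Eu_1,\dots,Eu_d).$$

The polynomial $G$ is the Jacobian determinant of $g_1,\dots,g_{d-1}$ with respect to $v_2,\dots,v_d$. By Cramer's rule there are vector fields $Y_1,\dots,Y_d$ of degree $O(1)$ that annihilate $v_1$ and every $g_j$, and satisfy $Y_iu_j=G\delta_{ij}$.

At any point of $Z$ where $G\ne0$, the formal implicit function theorem shows that $Z$ is smooth, with local co-ordinates $u_1,\dots,u_d$ and $t=v_1$. Write $\partial_1,\dots,\partial_d,\partial_t$ for the corresponding commuting derivations of the completed local ring. Evaluating on the co-ordinates gives
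\begin{equation}\label{eq:local}
D=G\,\partial_t,\qquad Y_i=G\,\partial_i,\qquad E=\sum_{i=1}^d\xi_i\partial_i.
\end{equation}
Fix an integer $K=O(1)$ that is at least $\Delta^{d-1}$ and at least the degrees of $D$, $E$ and all the $Y_i$. Put
$$c=\frac1{48dK^3},\qquad C_0=\frac{2dK}{c}.$$

\subsubsection{Refinement}
Let $z=(u^0,v^0)\in S$. Since $D(z)\ne0$, the fibre $Z\cap\{u=u^0\}$ has exactly one irreducible component through $z$. This component is a curve, it is smooth at $z$, and $D$ is tangent to it. We call it the \textit{$D$-curve} through $z$. In the same way $Z\cap\{v=v^0\}$ gives the \textit{$E$-curve} through $z$. By B\'ezout's theorem all these curves have degree at most $K$. There are at most $K|L|$ of the first kind and at most $K|P|$ of the second.

Set
$$k=\frac{|S|}{4K|L|},\qquad r_0=\frac{|S|}{4K|P|}.$$
If either is less than $C_0$ then $|S|\ll|P|+|L|$ and we are done. So suppose that $k,r_0,p\ge C_0$, and put
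$$r=\min(r_0,p),\qquad M=\min(kr,p).$$
Then $M\ge r\ge C_0$, and so $cM\ge cr\ge2dK$.

Repeatedly delete from $S$ the points of any $D$-curve with fewer than $k$ points remaining, and of any $E$-curve with fewer than $r_0$ remaining. At most $|S|/2$ points are lost. We are left with a non-empty set $S'$ such that every $D$-curve meeting $S'$ contains at least $k$ of its points, and every $E$-curve meeting $S'$ contains at least $r$.

Call $R\in F[u,v]$ \textit{null} if it vanishes on every $D$-curve that meets $S'$. If $R$ is null then so is $DR$, because $D$ is tangent to these curves.

\subsubsection{Differentiating across the curves}
The heart of the proof is that $E$ also preserves nullity, for polynomials of small enough degree.

\begin{lemma}\label{theorem:key}
If $R$ is null, $\deg_uR\le cr$ and $\deg_vR\le cM$, then $ER$ is null.
\end{lemma}

\begin{proof}
Let $m=\lfloor r/(4K^2)\rfloor$, so that $m<p$. For $0\le j\le m$ the polynomial $D^jR$ is null, and so it vanishes on $S'$. Its degree in $u$ is at most $cr+mK\le r/(2K)$. On an $E$-curve $v$ is constant, so $D^jR$ either has at most $r/2$ zeros there or vanishes identically. Hence
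\begin{equation}\label{eq:vanish}
R,DR,\dots,D^mR\ \text{ vanish on every $E$-curve that meets $S'$.}
\end{equation}

Now fix a $D$-curve $C$ that meets $S'$. For $\lambda\in F^d$ define a function on $C$ by
$$W_\lambda=\sum_{i=1}^d\lambda_i\,(Y_iR)|_C.$$
Since $u$ is constant on $C$, each $W_\lambda$ is given by a polynomial in $v$ of degree at most $cM+K\le2cM$.

Let $z\in S'\cap C$ and $0\le j\le m$. By \eqref{eq:local}, $\partial_t^jR$ is a combination of $R,DR,\dots,D^jR$ with coefficients in the local ring at $z$. By \eqref{eq:vanish} it vanishes along the $E$-curve through $z$. As $E$ is tangent to that curve,
$$0=(E\,\partial_t^jR)(z)=\Big(\partial_t^j\sum_{i=1}^d\xi_i(z)\,\partial_iR\Big)(z).$$
Here the $\xi_i(z)$ are constants. Since $t-t(z)$ is a local parameter on $C$ and $m<p$, the restriction of $\sum_i\xi_i(z)\partial_iR$ to $C$ vanishes at $z$ to order at least $m+1$. Multiplying by $G$, we find that
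\begin{equation}\label{eq:order}
W_{\xi(z)}\ \text{ vanishes at $z$ to order at least $m+1$.}
\end{equation}

Let $\Lambda\subseteq F^d$ be the subspace of those $\lambda$ for which $W_\lambda$ is identically zero. We claim that $\xi(z)\in\Lambda$ for every $z\in C$. This is clear if $\Lambda=F^d$. Otherwise, apply Lemma \ref{theorem:wronskian} with $T=D$ to a basis of the space $\{W_\lambda:\lambda\in F^d\}$. This is permitted because $2cMK<p$. The Wronskian $\Omega$ is not identically zero on $C$, and its degree in $v$ is at most $d(2cM+dK)\le3dcM$. So it has at most $3dKckr$ zeros on $C$, counted with multiplicity.

If $z\in S'\cap C$ and $\xi(z)\notin\Lambda$, then by \eqref{eq:order} and Lemma \ref{theorem:wronskian} the order of $\Omega$ at $z$ is at least $m+2-d\ge r/(8K^2)$. The number of such $z$ is therefore at most $24dK^3ck=k/2$. This leaves at least $k/2>K^2$ points $z\in C$ with $\xi(z)\in\Lambda$. If $\ell$ is any linear form vanishing on $\Lambda$, then $\ell(\xi)$ has degree at most $K$ and more than $K^2$ zeros on $C$, so it vanishes on $C$. This proves the claim.

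Finally, at every $z\in C$ with $G(z)\ne0$, equation \eqref{eq:local} and the claim give
$$G(z)\,(ER)(z)=W_{\xi(z)}(z)=0.$$
Such points are dense in $C$, so $ER$ vanishes on $C$.
\end{proof}

\subsubsection{Descent}
Put $a=\lfloor cM/2\rfloor$ and $b=\lfloor cr\rfloor$. Both are positive and less than $p$. Let $V$ be the space of polynomials in $u_1,v_1,\dots,v_d$ that have degree at most $b$ in $u_1$ and total degree at most $a$ in $v$.

\begin{lemma}\label{theorem:descent}
No non-zero element of $V$ is null.
\end{lemma}

\begin{proof}
Suppose otherwise, and choose a non-zero null $R\in V$ of least total degree. By Lemma \ref{theorem:key} the polynomial $ER=\xi_1\,\partial R/\partial u_1$ is null. The $D$-curves are irreducible and $\xi_1$ is non-zero on $S'$, so $\partial R/\partial u_1$ is null. By minimality it is zero. Since $b<p$, this means that $R$ depends only on $v$.

Applying at most $d$ of the operators $D$ and $E$ to $R$, in any order, gives a polynomial of degree at most $dK\le cr$ in $u$ and at most $a+dK\le cM$ in $v$. By induction and Lemma \ref{theorem:key}, all of these polynomials are null. Hence $XR$ is null for every bracket $X$ of length at most $d$.

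Let $C$ be a $D$-curve that meets $S'$. Regularity is an open condition on $Z$, so regular points are dense in $C$. At such a point $z$ the brackets span the tangent space $T_zZ$, and so the differential of $R$ vanishes on $T_zZ$. This space has dimension $d+1$. Its projection to the $v$ co-ordinates has one-dimensional kernel, because $E(z)\neq0$, and so is onto. As $R$ depends only on $v$, every $\partial R/\partial v_i$ vanishes at $z$.

Thus every $\partial R/\partial v_i$ is null, and so is zero by minimality. Since $a<p$, it follows that $R$ is a non-zero constant. Such a polynomial is not null, which is a contradiction.
\end{proof}

\subsection{Concluding the proof}
An element of $V$ vanishes on a $D$-curve as soon as it vanishes at $Ka+1$ points of that curve. So nullity can be imposed by at most $K|L|(Ka+1)$ linear conditions. Lemma \ref{theorem:descent} therefore gives
$$K|L|(Ka+1)\ge\dim V=(b+1)\binom{a+d}{d}.$$
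Hence there is a constant $c_1>0$, depending only on $d$ and $\Delta$, such that
\begin{equation}\label{eq:count}
|L|>c_1\,r\min(kr,p)^{d-1}.
\end{equation}

Suppose first that $|L|\le c_1p^d$, which is automatic in characteristic zero. Then \eqref{eq:count} rules out $r=p$, so $r=r_0$. If $kr\le p$ then \eqref{eq:count} reads
$$|L|\gg k^{d-1}r^d\gg\frac{|S|^{2d-1}}{|L|^{d-1}|P|^d},$$
and so $|S|\ll(|P||L|)^{d/(2d-1)}$. If $kr>p$ then it gives $|S|\ll|P||L|/p^{d-1}$. This proves the theorem whenever $|L|\le c_1p^d$.

If $|L|>c_1p^d$, split $L$ into $O(|L|/p^d)$ parts of size at most $c_1p^d$. We have
$$(p^d|P|)^{\frac d{2d-1}}=(p|P|)^{\frac d{2d-1}}(p^d)^{\frac{d-1}{2d-1}}\le p|P|+p^d.$$
So by the case already proved, each part has $O(p|P|+p^d)$ regular incidences with $P$. The total is $O(|P||L|/p^{d-1}+|L|)$, and Theorem \ref{theorem:main} follows.

\section{Proofs of the applications}
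\subsection{Translates of a curve}
We prove Theorem \ref{theorem:translates}. As before, we may assume that $F$ is algebraically closed and $p>\Delta$. Write $w_1,\dots,w_d$ for the co-ordinates on the space containing $\Gamma$. None of them is constant on $\Gamma$.

For $2\le i\le d$, the closure of the projection of $\Gamma$ to the $(w_1,w_i)$-plane is defined by an irreducible polynomial $h_i$ of degree at most $\Delta$. It involves $w_i$, because $w_1$ is not constant on $\Gamma$. As $p>\Delta$, the derivative $\partial h_i/\partial w_i$ is non-zero. It is not divisible by $h_i$, so it is not identically zero on $\Gamma$. Hence the vector field
$$TR=\det(\nabla_wR,\nabla_wh_2,\dots,\nabla_wh_d)$$
is tangent to $\Gamma$ and is non-zero at a general point of $\Gamma$.

Put $\tau_j=(T^jw_1,\dots,T^jw_d)$. Then $\Omega=\det(\tau_1,\dots,\tau_d)$ is the Wronskian of $1,w_1,\dots,w_d$. By Lemma \ref{theorem:wronskian} it is not identically zero on $\Gamma$, so it vanishes at only $O(1)$ points of $\Gamma$. These points account for $O(|P|)$ of the pairs to be counted.

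Now take $g_{i-1}(u,v)=h_i(v-u)$. In the co-ordinates $(u,w)$, where $w=v-u$, we have
$$D=T,\qquad E=\pm(\tau_1\cdot\nabla_u-T).$$
Bracketing $E$ with $D$ a total of $j\ge1$ times gives $\pm\tau_{j+1}\cdot\nabla_u$. So the span of the brackets of length at most $d$ contains $T$ and $\tau_1\cdot\nabla_u,\dots,\tau_d\cdot\nabla_u$. Every incidence with $w\in\Gamma$ and $\Omega(w)\ne0$ is therefore regular. Theorem \ref{theorem:main} completes the proof.

\subsection{Mean values}
We prove Theorem \ref{theorem:mean}. Put $N=|A|\ge1$. The image of $\gamma$ is an irreducible curve of degree at most $\Delta$ that lies in no hyperplane, and $\gamma$ is at most $\Delta$-to-one.

\begin{lemma}\label{theorem:step}
Let $L\subseteq\Fp^d$, and let $n(v)$ be the number of $(u,a)\in L\times A$ with $u+\gamma(a)=v$. Then
$$\sum_vn(v)^2\lesssim N|L|\,r_*,\qquad\text{where } r_*=1+\Big(\frac{|L|}{N^{d-1}}\Big)^{1/d}+\frac{|L|}{p^{d-1}}.$$
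\end{lemma}

\begin{proof}
Let $C$ be a large constant. Since $\sum_v n(v)=N|L|$, the points with $n(v)<Cr_*$ contribute $O(N|L|r_*)$. As $n(v)\le N$, the other points lie in $O(\log p)$ sets $P_r=\{v:r\le n(v)<2r\}$ with $Cr_*\le r\le N$.

Apply Theorem \ref{theorem:translates} to $P_r$ and $L$. If $C$ is large enough, the terms $|P_r||L|/p^{d-1}$ and $|P_r|$ can be absorbed on the left, leaving
$$r|P_r|\ll(|P_r||L|)^{\frac d{2d-1}}+|L|.$$
If the last term dominates then $r^2|P_r|\ll N|L|$. Otherwise $r^{2d-1}|P_r|^{d-1}\ll|L|^d$. Using $|L|\le N^{d-1}r_*^d$ and $r\ge r_*$, we then get
$$r^2|P_r|\ll|L|\,(|L|/r)^{\frac1{d-1}}\le N|L|r_*.$$
Summing over the sets $P_r$ proves the lemma.
\end{proof}

Let $\nu_s$ be the distribution of $\gamma(a_1)+\dots+\gamma(a_s)$ for independent uniform $a_i\in A$. Put
$$Q_s=\|\nu_s\|_2^2=J_s(A)/N^{2s},$$
so that $Q_0=1$. The non-zero values of $\nu_s$ lie in $[N^{-s},1]$. So its support splits into $O(\log p)$ sets of the form $L=\{u:\lambda\le\nu_s(u)<2\lambda\}$. Each satisfies $\lambda|L|\le1$ and $\lambda^2|L|\le Q_s$, and hence
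$$\lambda^2|L|^{1+1/d}=(\lambda^2|L|)^{1-1/d}(\lambda|L|)^{2/d}\le Q_s^{1-1/d}.$$
The triangle inequality in $\ell^2$ and Lemma \ref{theorem:step} now give
\begin{equation}\label{eq:recurrence}
Q_{s+1}\lesssim\max_{L}\frac{\lambda^2|L|r_*}{N}
\le\frac{Q_s}{N}+Q_s^{1-1/d}N^{-\frac{2d-1}{d}}+Q_\infty,
\end{equation}
where $Q_\infty=N^{-1}p^{1-d}$.

Suppose that $Q_s\lesssim N^{-e}+Q_\infty$ for some $0\le e\le2d-1$. Since
$$Q_\infty^{1-1/d}N^{-\frac{2d-1}d}\le Q_\infty+N^{-(2d-1)},$$
it follows from \eqref{eq:recurrence} that $Q_{s+1}\lesssim N^{-e'}+Q_\infty$, with
$$e'=\min\Big\{e+1,\ \Big(1-\frac1d\Big)e+\frac{2d-1}{d}\Big\}.$$
Starting from $e=0$ at $s=0$, we obtain $e=s$ for $s\le d$. After that, each step multiplies $2d-1-e$ by $1-1/d$. So for $s\ge d$ we may take $e=2d-1-\theta_s$, which is Theorem \ref{theorem:mean}.

\subsection{Bilinear sums}
We prove Theorem \ref{theorem:bilinear}. Absorb the one-variable terms of $f$ into the weights. Since $f$ has rank $d$, we may then write $f(x,y)=\gamma(x)\cdot\eta(y)$, where each of $\gamma$ and $\eta$ consists of $d$ linearly independent polynomials of degree at most $\Delta$ with no constant term. Define $\nu_s$ and $Q_s$ from $(\gamma,A)$ as above, and define $Q_s'$ in the same way from $(\eta,B)$.

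Put $\sigma=|\Sigma_f(A,B)|/(|A||B|)$. By H\"older's inequality there are numbers $\beta'(b)$ of modulus $1$ such that
$$\sigma^s\le\frac1{|B|}\sum_{b\in B}\beta'(b)\Big(\frac1{|A|}\sum_{a\in A}\alpha(a)e_p(\gamma(a)\cdot\eta(b))\Big)^s
\le\sum_{v\in\Fp^d}\nu_s(v)|\Phi(v)|,$$
where $\Phi(v)=|B|^{-1}\sum_b\beta'(b)e_p(v\cdot\eta(b))$. Applying H\"older's inequality again, followed by Cauchy--Schwarz and orthogonality, gives
$$\sigma^{2s^2}\le\Big(\sum_v\nu_s(v)|\Phi(v)|^s\Big)^2\le Q_s\sum_v|\Phi(v)|^{2s}\le p^dQ_sQ_s'.$$
By Theorem \ref{theorem:mean}, the right-hand side is
$$\lesssim p^{2\theta_s}\left(\frac{p^d}{(|A||B|)^{2d-1}}+\frac{p}{|A||B|^{2d-1}}+\frac{p}{|A|^{2d-1}|B|}+\frac{p^{2-d}}{|A||B|}\right).$$

Each of the four terms in the bracket is at most $p^{-\epsilon}$. For the first this is because $\frac12+\kappa=\frac d{2d-1}$. For the second we have
$$|A||B|^{2d-1}\ge p^{\frac12+\kappa+\epsilon+(2d-2)\kappa}=p^{1+\epsilon}.$$
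The third is symmetric to the second, and the fourth is immediate. Our choice of $s$ gives $\theta_s\le d\exp(-(s-d)/d)\le\epsilon/4$. So $\sigma^{2s^2}\lesssim p^{-\epsilon/2}$, and therefore $\sigma\ll p^{-\epsilon/(5s^2)}$.

The statement about extractors follows because $tf$ has the same rank and degree as $f$ for every $t\neq0$.

\subsection{Sets with small doubling}
We prove Corollary \ref{theorem:doubling}. For (i), apply Theorem \ref{theorem:translates} with $L=H$ and $P=H+H$. There are at least $|H||H\cap\Gamma|$ pairs, and dividing by $|H|$ gives the result.

For (ii) we may assume that $p>d$, as otherwise the bound is trivial. Take $L$ and $P$ to be the $d$-fold Cartesian powers of $A$ and $A\cdot A$, and put
$$g_{i-1}=u_1v_i-u_iv_1-(b_i-b_1)u_1u_i\qquad(2\le i\le d).$$
On the part of $Z$ where all the $u_i$ and $v_i$ are non-zero, there are co-ordinates $(u,x)$ with $v_i=u_i(x+b_i)$. There we have
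$$Dv_1=u_1^{d-1}\ne0,\qquad Eu_1=(-u_1)^{d-1}\prod_{i\ge2}(x+b_i)\ne0.$$
So up to non-vanishing factors, $D$ and $E$ are
$$\partial_x\qquad\text{and}\qquad\partial_x-\sum_i\frac{u_i}{x+b_i}\,\partial_{u_i}.$$
By the Leibniz rule, such factors do not change the span of the brackets of length at most $d$. This span therefore contains $\partial_x$ and $\sum_i(x+b_i)^{-j}u_i\partial_{u_i}$ for $1\le j\le d$. These are independent by Vandermonde's determinant, so every incidence in $L\times P$ is regular.

Each $x\in(A-b_1)\cap\dots\cap(A-b_d)$ gives $|A|^d$ incidences, and different $x$ give different incidences. Applying Theorem \ref{theorem:main} and dividing by $|A|^d$ proves (ii).

\section*{Appendix: Proof of Lemma \ref{theorem:wronskian}}
Let $t$ be a local parameter on $C$ at $z$. In the completed local ring we have $T=\omega\,d/dt$ with $\omega(0)\ne0$. Row operations give
$$\Omega=\omega^{e(e-1)/2}\det\big((d/dt)^{i-1}f_j\big).$$
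A change of basis for the span of the $f_j$ multiplies $\Omega$ by a non-zero constant. So we may assume that $f_j=t^{o_j}+(\text{higher powers of }t)$, with $0\le o_1<\dots<o_e$. By B\'ezout's theorem, $o_e\le a\deg C<p$.

Every term of the last determinant has order at least $\sum_j(o_j-j+1)$. The coefficient of this power of $t$ is
$$\det\big(o_j(o_j-1)\cdots(o_j-i+2)\big)_{i,j}=\prod_{i<j}(o_j-o_i),$$
which is non-zero in $F$. So $\Omega$ is not identically zero on $C$, and its order at $z$ is exactly $\sum_j(o_j-j+1)$. Each summand is non-negative, so this order is at least $o_e-e+1$. Finally, no non-trivial combination of the $f_j$ vanishes to order greater than $o_e$. Hence $o_e\ge n$, and the lemma follows.

\end{document}
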